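# Every finitely presented group embeds in the fundamental group of a smooth projective surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finitely presented group is a subgroup of the fundamental group of a smooth complex projective surface. In particular, there is a Kähler group with unsolvable word problem. The same construction gives a smooth projective surface for which the image of the Hurewicz map $\pi_2\otimes\mathbb Q\to H_2$ is not a sub-Hodge structure. This answers a question of Eyssidieux negatively, and shows that the Hodge theory of schematic homotopy types does not extend to ordinary homotopy groups.

## 1. Introduction

Non-abelian Hodge theory constrains the fundamental group and the homotopy type of a smooth projective variety through their finite-dimensional local systems. We settle two questions about how far such constraints reach the group and the homotopy type themselves.

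### Subgroups

Serre asked which groups are fundamental groups of smooth projective varieties. If singularities are allowed, every finitely presented group occurs (Simpson [Si2], Kapovich–Kollár [KK]). In the smooth case there are strong restrictions [Si1, ABCKT], and exotic behaviour has been produced one property at a time. Toledo [To] found groups that are not residually finite. Dimca, Papadima and Suciu [DPS] found groups with infinitely generated homology. Hu and Wu [HW] recently found infinite groups with no nontrivial finite quotient. To my knowledge, it was not known whether any finitely presented group is excluded as a subgroup of a Kähler group, or whether a Kähler group can have unsolvable word problem.

**Theorem A.** *For every finitely presented group $H$ there is a smooth connected complex projective surface $X$ such that $H$ embeds in $\pi_1(X)$.*

Higman [Hi] proved that a finitely generated group embeds in a finitely presented group if and only if it is recursively presented. He also showed that one finitely presented group contains all recursively presented groups. Together with the Novikov–Boone theorem, this gives the following.

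**Corollary.**

1. *A finitely generated group embeds in a Kähler group if and only if it is recursively presented.*
2. *There is a single smooth projective surface whose fundamental group contains every finitely presented group. This fundamental group has unsolvable word problem, and contains $\mathbb Q$, a free abelian group of infinite rank, and every finite group.*

### Hodge structures on homotopy groups

For simply connected smooth varieties, Morgan [Mo] put mixed Hodge structures on the rational homotopy groups. For arbitrary fundamental groups, Katzarkov–Pantev–Toën [KPT] and Pridham [Pr] constructed Hodge structures on the schematic homotopy type. These reach the ordinary homotopy groups only under extra hypotheses.

Pridham obtains Hodge structures on $\pi_n(X)\otimes\mathbb R$ when $\pi_1(X)$ is algebraically good and the higher homotopy groups have finite rank. Under topological hypotheses that include goodness, [KPT, Theorem 4.3.1] shows that the image of $\pi_n(X)\to H_n(X)$ is a sub-Hodge structure. For $n=2$, this addresses a question of Eyssidieux. We show that the general answer is no.

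Write $\operatorname{Sph}(X)$ for the image of $\pi_2(X)\otimes\mathbb Q$ in $H_2(X,\mathbb Q)$.

**Theorem B.** *There is a smooth connected complex projective surface $X$ for which neither $\operatorname{Sph}(X)\subset H_2(X,\mathbb Q)$ nor $H^2(\pi_1(X),\mathbb Q)\subset H^2(X,\mathbb Q)$ is a sub-Hodge structure.*

For this surface, no action of $\mathbb C^*$ on $\pi_2(X)\otimes\mathbb R$, even as a discrete group, is compatible with the Hodge structure on $H_2(X,\mathbb R)$.

### Method

We first realize the desired topology in a cover of the complex $2$-ball branched along finitely many lines. We then translate the lines by a deep congruence subgroup of an arithmetic lattice. Morse theory shows that the cover branched along all the translates splits, up to homotopy, into pieces joined by arcs. One piece is the original cover.

The outcome resembles relative hyperbolization [DJW]. The use of congruence subgroups to separate totally geodesic submanifolds goes back to Millson [Mi], and totally geodesic divisors were used to build exotic projective groups in [To]. Apart from classical results, we use one theorem.

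**Theorem (Stover–Toledo [ST, Theorem 1.2 and Propositions 2.6, 2.11]).** *Let $Y_0$ be a smooth compact quotient of the complex $2$-ball by a congruence arithmetic lattice of simple type, that is, one defined by a Hermitian form over a CM field. Let $D\subset Y_0$ be a smooth totally geodesic curve. Then the pullback of $\mathcal O(D)$ to some finite unramified cover of $Y_0$ is the square of a holomorphic line bundle.*

## 2. Branched covers of the ball

Let $B\subset\mathbb C^2$ be the open unit ball for the standard Hermitian product $\langle\ ,\ \rangle$. Convexity always refers to the real affine structure of $\mathbb C^2$.

A *line* is a nonempty intersection of $B$ with a complex affine line. An *arrangement* $A$ is a locally finite set of lines, no three of which have a common point. Its *nodes* are the intersection points of pairs of lines. Its *flats* are $B$, the lines and the nodes. We write $F_z$ for the smallest flat containing $z$. A finite arrangement is *generic* if no two of its lines have closures meeting on $\partial B$.

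A *colouring* is a partition $A=A_1\sqcup\dots\sqcup A_r$ into nonempty sets. We only need $r=1$ and $r=2$. Choose holomorphic functions $f_k$ on $B$ with divisors $A_k$, and put
$$Z=Z(A)=\{(z,w)\in B\times\mathbb C^r : w_k^2=f_k(z)\text{ for }1\le k\le r\}.$$
For $V\subset B$, let $Z_V$ be its preimage in $Z$.

A nowhere vanishing holomorphic function on a convex open set has a square root. So for convex open $V$, the cover $Z_V$ depends only on the coloured lines meeting $V$.

The surface $Z$ is connected. Its only singularities are ordinary double points $\mathbb C^2/\{\pm1\}$, lying over the nodes whose two lines have the same colour. It is therefore an oriented rational homology manifold, and $H_2(Z,\mathbb Q)$ has an intersection pairing.

A flow tangent to all the lines lifts to $Z$. If $w_k\neq0$, continue this square root along the orbit. If $w_k=0$, keep it zero. The lift is continuous because $|w_k|^2=|f_k|$.

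Similarly, a small perturbation of a generic arrangement does not change the oriented homeomorphism type of $Z$. Indeed, the lines cross normally, are transverse to $\partial B$, and are disjoint near $\partial B$. Hence the perturbation is induced by an isotopy of $\overline B$, which lifts in the same way.

**Lemma 2.1.** *Let $V\subset V'$ be open subsets of $B$. Suppose a smooth vector field on $V'$ is tangent to the lines and has a flow defined for all positive time. Suppose also that $V$ is forward invariant and that every forward orbit enters $V$. Then $Z_V\to Z_{V'}$ is a homotopy equivalence.*

*Proof.* The lifted flow preserves $Z_V$ and carries any compact subset of $Z_{V'}$ into $Z_V$ in finite time. So the inclusion is a weak equivalence. Both spaces are triangulable. ∎

**Lemma 2.2.** *Let $V\subset B$ be convex and open, and meet only finitely many lines. Let $K\subset V$ be either a convex open set or a compact convex polytope. If $K$ meets every flat that meets $V$, then $Z_K\to Z_V$ is a homotopy equivalence.*

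*Proof.* First let $K$ be open. Choose $q_F\in F\cap K$ for each flat $F$ meeting $V$, and let $P\subset K$ be the convex hull of these points. For $z$ near a given point $y$, we have $q_{F_y}\in F_y\subset F_z$. A partition of unity therefore gives a smooth map $q:V\to P$ with $q(z)\in F_z$ for all $z$. The vector field $q(z)-z$ is tangent to the lines, and its orbits satisfy
$$z(s)\in e^{-s}z(0)+(1-e^{-s})P .$$
Lemma 2.1 applies.

Now let $K$ be a polytope. The compact semianalytic set $Z_K$ has a neighbourhood $\mathcal N\subset Z_V$ that deformation retracts onto it. Choose a convex open neighbourhood $K'$ of $K$ such that
$$Z_K\subset Z_{K'}\subset\mathcal N\subset Z_V .$$
Both $Z_K\to\mathcal N$ and $Z_{K'}\to Z_V$ are homotopy equivalences. Hence all these inclusions are. ∎

Taking $K$ to be a point gives a special case that we will use repeatedly.

**(2.3)** *If a nonempty convex open set $V$ meets at most one line, then $Z_V$ is a finite disjoint union of contractible spaces.*

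## 3. A finite arrangement containing a given group

Let $W=\langle a_1,\dots,a_n\mid a_1^2,\dots,a_n^2\rangle$. For a quotient $G$ of $W$ by words of even length, write $G^+$ for its subgroup of even elements.

**Lemma 3.1.** *Every finitely presented group $H$ embeds in $G^+$ for some group*
$$G=W/\langle\!\langle\, a_iu_ja_iu_j^{-1}\ :\ 1\le i\le n,\ 1\le j\le m\,\rangle\!\rangle,\qquad u_j\in W,\quad n,m\ge1 .$$

*Proof.* First, any finitely presented group embeds in a finitely presented perfect group. Its free product with $\mathbb Z$ is generated by finitely many elements of infinite order. Amalgamate a copy of $\mathrm{Alt}(5)*\mathrm{Alt}(5)$ along each of the corresponding infinite cyclic subgroups. The result is generated by perfect subgroups.

So embed $H$ in a finitely presented perfect group $P$. Following the mitosis construction of [BDH], form the double HNN extension
$$P_1=\langle P\times P,\ s,\ d\mid s(p,1)s^{-1}=(1,p),\ \ d(p,1)d^{-1}=(p,p)\ \ (p\in P)\rangle .$$
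It is finitely presented. Embed it in a finitely presented perfect group $P_2$, and put $Q=(P_2\times P_2)\rtimes\mathbb Z/2$, where $\mathbb Z/2$ swaps the factors.

Since $P_2$ is perfect, the swap normally generates $Q$. So $Q$ is generated by finitely many involutions, and $Q=W/\langle\!\langle u_1,\dots,u_m\rangle\!\rangle$ for suitable $n$ and $u_j$. The corresponding group $G$ is a central extension of $Q$.

We claim that this extension splits over $P\times1\subset P_1\subset Q$. The preimages in $G$ of $P\times1$ and $1\times P$ commute, because their commutator pairing is bimultiplicative with central values and $P$ is perfect. Fix lifts $\tilde s,\tilde d$ of $s,d$. For $p\in P$, choose a lift $x$ of $(p,1)$ and set
$$\psi(p)=(\tilde dx\tilde d^{-1})(\tilde sx\tilde s^{-1})^{-1}.$$
This element lies over $(p,1)$ and does not depend on $x$. Since $\psi(p')$ commutes with $\tilde sx\tilde s^{-1}$,
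$$\psi(pp')=(\tilde dx\tilde d^{-1})\,\psi(p')\,(\tilde sx\tilde s^{-1})^{-1}=\psi(p)\psi(p').$$
Thus $\psi$ embeds $P$ in $G$. Its image lies in $G^+$ because $P$ is perfect. ∎

**Proposition 3.2.** *For $G$ as in Lemma 3.1, there is a generic finite arrangement $A$, with one colour and at least one node, such that $\pi_1(Z(A))\cong G^+$.*

*Proof.* **Step 1: generators.** Choose distinct points $c_1,\dots,c_n$ in the unit disc $\Delta$. Let $A^0$ consist of the disjoint lines $L_i=\{z_1=c_i\}$. Then $Z(A^0)$ deformation retracts onto
$$\Sigma=\Big\{(x,w)\in\Delta\times\mathbb C: w^2=\prod_i(x-c_i)\Big\}.$$
Identify $W$ with $\pi_1(\Delta\setminus\{c_1,\dots,c_n\})$ modulo the squares of the standard meridians. Then $\pi_1(\Sigma)=W^+$.

Consider a path from $c_i$ to $c_i$ that otherwise avoids the branch points. Its *double* is the loop in $\Sigma$ that follows one lift of the path and returns along the other. Up to orientation, the free homotopy class of the double is unchanged by a sufficiently small uniform perturbation among such paths. Away from the endpoints this follows from homotopy lifting. Near the endpoints it holds because a small disc about $c_i$ has a disc as its preimage.

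For each pair $(i,j)$, take the path that goes from $c_i$ to the base point along the standard arc, follows a loop representing $u_j$, and returns along the standard arc. Its double represents $(a_iu_ja_iu_j^{-1})^{\pm1}$. Conjugation by $a_i$ inverts this element, so its normal closures in $W^+$ and in $W$ agree. Attaching discs to $\Sigma$ along all these doubles therefore gives a space with fundamental group $G^+$. We will realize each disc by a chain of small lines.

**Step 2: Legendrian arcs.** Over $\Delta$, the projection $z_1:\partial B\to\overline\Delta$ is a trivial circle bundle, and its fibre over $c_i$ is $\partial L_i$. Lift our paths to $\partial B$. By general position and $C^0$ Legendrian approximation [Ge, §3.3], we may replace them by pairwise disjoint smooth embedded arcs $\xi:[0,\ell]\to\partial B$ such that:

- $|\xi'|=1$ and $\langle\xi',\xi\rangle=0$;
- $\xi$ meets the circles $\partial L_1,\dots,\partial L_n$ only at its two endpoints, and is perpendicular to them there in the round metric.

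For the endpoint condition, note that the contact plane contains a direction perpendicular to the circle. Begin with a short great-circle arc in that direction, and approximate only the remaining part.

**Step 3: chains of lines.** Fix one arc $\xi$, with endpoints on $\partial L_i$. For a large integer $k$, put $\varepsilon=\ell/k$ and $\xi_\nu=\xi(\nu\varepsilon)$ for $0\le\nu\le k$. Define a line and two caps, $M_\nu\subset C'_\nu\subset C_\nu$, by
$$M_\nu=\{z\in B:\langle z,\xi_\nu\rangle=\cos\tfrac{2\varepsilon}3\},$$
$$C'_\nu=\{z\in B:\operatorname{Re}\langle z,\xi_\nu\rangle\ge\cos\tfrac{2\varepsilon}3\},\qquad C_\nu=\{z\in B:\operatorname{Re}\langle z,\xi_\nu\rangle>\cos\tfrac{3\varepsilon}4\}.$$
Do this for every arc. For $k$ large, the following hold.

(a) *The closures of $C_\mu$ and $C_\nu$ are disjoint if $|\mu-\nu|\ge2$. Caps from different arcs also have disjoint closures.* The caps have angular radius $3\varepsilon/4$, while nonconsecutive centres are at spherical distance at least $(2-o(1))\varepsilon$.

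(b) *For $0<\nu<k$, the set $\overline{C_\nu}$ misses the closures of all lines of $A^0$. For $\nu=0,k$, it meets only $\overline{L_i}$ among them.* By perpendicularity, each interior centre is at spherical distance at least $(1-o(1))\varepsilon$ from all the boundary circles. Moreover, the closure of a line is the convex hull of its boundary circle.

(c) *Both $M_0$ and $M_k$ meet $L_i$.* Write $\xi_0=(c_i,b)$. On the points $z=(c_i,sb)\in L_i$ with $0<s<1$, the function $\langle z,\xi_0\rangle$ takes every value in $(|c_i|^2,1)$. The same applies to $\xi_k$.

(d) *$M_\nu$ meets $M_{\nu+1}$.* Differentiating $\langle\xi',\xi\rangle=0$ gives $\langle\xi'',\xi\rangle=-1$. Hence
$$\theta:=\langle\xi_{\nu+1},\xi_\nu\rangle=1-\varepsilon^2/2+O(\varepsilon^3).$$
The two affine lines therefore meet at a point $z$ with
$$|z|^2=\cos^2\tfrac{2\varepsilon}3\cdot\frac{2-2\operatorname{Re}\theta}{1-|\theta|^2}=\frac{2\cos^2\frac{2\varepsilon}3}{1+\operatorname{Re}\theta+O(\varepsilon^4)}=1-\tfrac7{36}\varepsilon^2+O(\varepsilon^3)<1 .$$

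Let $A$ consist of $A^0$ and all the lines $M_\nu$ from all the arcs. By (a) and (b), it is a generic arrangement whose only nodes are those in (c) and (d).

**Step 4: the homotopy type of $Z=Z(A)$.** Let $V$ be the complement in $B$ of all the caps $C'_\nu$. It is convex and open, misses every $M_\nu$, and meets every line of $A^0$. So $Z_V\cong Z(A^0)_V$, and by Lemma 2.2 the projection $Z_V\to\Sigma$ is a homotopy equivalence.

For each arc put $C=C_0\cup\dots\cup C_k$. These sets are disjoint, and together with $V$ they cover $B$.

Each $C_\nu$ meets three lines and contains two nodes, both on $M_\nu$. Apply Lemma 2.2 to the segment joining these nodes. This segment lies in the branch locus, so $Z_{C_\nu}$ is contractible. The set $C_\nu\cap C_{\nu+1}$ meets two lines and contains their node, so its preimage is also contractible. By (a), $Z_C$ is contractible.

Next consider $V\cap C$. The convex set $V\cap C_\nu$ meets no line if $0<\nu<k$. For $\nu=0,k$ it meets exactly the line $L_i$, by the proof of (c). The convex set $V\cap C_\nu\cap C_{\nu+1}$ meets no line. It is nonempty, as one sees by moving the node $M_\nu\cap M_{\nu+1}$ slightly towards the origin.

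Thus $Z_{V\cap C}$ is covered by a cyclic chain of contractible open sets with contractible consecutive intersections. There is one set over each end cap and there are two over each interior cap. So $Z_{V\cap C}$ is homotopy equivalent to a circle. This circle is the double of a path from $L_i$ to $L_i$ that runs through the sets $V\cap C_\nu$ in order. The caps have diameter $O(\varepsilon)$, so this path can be taken uniformly close to $\xi$.

Hence $Z$ is homotopy equivalent to $\Sigma$ with a disc attached along each double from Step 1. ∎

## 4. From finite arrangements to projective surfaces

**Theorem 4.1.** *Let $A$ be a generic finite coloured arrangement with at least one node. There exist a connected projective surface $X_0$ with only ordinary double points, a finite surjective morphism $X_0\to Y$ to a smooth compact ball quotient, and an open subset $X_A\subset X_0$, with the following properties.*

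1. *There is a homotopy equivalence $X_A\to Z(A)$ preserving intersection pairings.*
2. *The map $\pi_1(X_A)\to\pi_1(X_0)$ is injective.*
3. *$\operatorname{Sph}(X_0)$ is spanned by classes of maps $S^2\to X_A$ and classes of maps $S^2\to X_0\setminus X_A$.*

The proof occupies this section.

### 4.1. Rationality and constants

Let $E=\mathbb Q(\sqrt2,\sqrt{-1})\subset\mathbb C$, with ring of integers $\mathcal O_E$, and let
$$\Phi(x,y)=x_1\bar y_1+x_2\bar y_2-\sqrt2\,x_3\bar y_3 .$$
The map $z\mapsto\hat z=(z_1,z_2,2^{-1/4})$ identifies $B$ with the set of $\Phi$-negative one-dimensional subspaces of $\mathbb C^3$. Every line in $B$ has the form
$$L_v=\{z\in B:\Phi(\hat z,v)=0\},\qquad\Phi(v,v)>0 .$$
Since $E$ is dense in $\mathbb C$, we may perturb $A$ and assume that $A=\{L_1,\dots,L_n\}$, where $L_i=L_{v_i}$ and $v_i\in\mathcal O_E^3$.

The group $U(\Phi)\cong U(2,1)$ acts transitively on $B$ by projective transformations. It preserves the complex hyperbolic distance $d$, normalized by
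$$\cosh d(z,w)=\frac{|1-\langle z,w\rangle|}{\sqrt{(1-|z|^2)(1-|w|^2)}} .$$
Lines are totally geodesic. The open metric balls $D(x,s)$ are ellipsoids, hence convex. We write $B_\lambda=D(0,\lambda)=\{|z|<\tanh\lambda\}$.

The *foot* $p_F$ of a flat $F$ is its point nearest to $0$. For $z$ on a line $L$ we have $\langle z,p_L\rangle=|p_L|^2$, so
$$\cosh d(0,z)=\cosh d(0,p_L)\,\cosh d(p_L,z).\tag{4.2}$$

Choose $\rho$ so that $B_\rho$ meets every flat of $A$. Next choose $t>0$ with the following property.

**(4.3)** *Every ball $D(x,s)$ with $s\le d(0,x)-t$ meets at most one line of $A$.*

To see that $t$ exists, put $e=x/|x|$. By symmetry and convexity, if $D(x,s)$ contains $z$ then it contains $(\operatorname{Re}\langle z,e\rangle)e$. Hence $D(x,s)$ lies in the cap $\operatorname{Re}\langle z,e\rangle>\tanh t$. The Euclidean diameter of this cap tends to zero as $t\to\infty$. Since $A$ is generic, the closures of its lines are disjoint near $\partial B$, and (4.3) follows for large $t$.

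Finally, choose $T>0$ with $\cosh T>e^{t+\rho}$, so that in particular $T>t$. Put
$$R=4(T+\rho+1).$$
All these constants depend only on $A$.

### 4.2. The lattice

The Galois conjugate of $\Phi$ under $\sqrt2\mapsto-\sqrt2$ is positive definite. So $\Phi$ is anisotropic over $E$. For $N\ge3$, the group
$$\Gamma=\Gamma(N)=\{\gamma\in U(\Phi)\cap GL_3(\mathcal O_E):\gamma\equiv1\bmod N\}$$
is a torsion-free congruence lattice of simple type. It acts freely, properly and cocompactly on $B$ [BHC]. Let $\mathcal A$ be the set of all lines $\gamma L_i$ with $\gamma\in\Gamma$.

**Lemma 4.4.** *For $N$ sufficiently large, the following hold.*

1. *For each $x\in B$ there is $g\in U(\Phi)$ such that $\gamma L_i=gL_i$ whenever $\gamma\in\Gamma$ and $\gamma L_i$ meets $D(x,R)$.*
2. *$d(0,\gamma0)>R$ for every $\gamma\ne1$ in $\Gamma$.*

*Proof.* Part 2 holds because only finitely many elements of $\Gamma(1)$ move $0$ by at most $R$.

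For part 1, suppose that $\gamma L_i$ and $\gamma'L_j$ both meet $D(x,R)$. We claim that
$$\Phi(\gamma v_i,\gamma'v_j)=\Phi(v_i,v_j).\tag{4.5}$$
Vectors $v$ of a fixed positive norm for which $L_v$ meets $B_R$ form a bounded subset of $\mathbb C^3$. Moving $x$ to $0$, we see that the left side of (4.5) is bounded in terms of $R$ and $v_1,\dots,v_n$ alone. Its conjugates under $\sqrt2\mapsto-\sqrt2$ are bounded by the Cauchy–Schwarz inequality. So all conjugates of the difference of the two sides are bounded independently of $N$. This difference lies in $N\mathcal O_E$, so it vanishes for large $N$.

Now list all pairs $(\gamma_\alpha,i_\alpha)$ for which $\gamma_\alpha L_{i_\alpha}$ meets $D(x,R)$. By (4.5), the families $(v_{i_\alpha})$ and $(\gamma_\alpha v_{i_\alpha})$ have the same Gram matrix. Since $\Phi$ is anisotropic, an $E$-linear combination vanishes exactly when its norm vanishes. So the two families satisfy the same linear relations over $E$. Thus $v_{i_\alpha}\mapsto\gamma_\alpha v_{i_\alpha}$ defines an isometry between subspaces of $E^3$. By Witt's theorem it extends to the required $g$. ∎

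Fix such an $N$. The lemma has these consequences:

- $\mathcal A$ is an arrangement, and any ball of radius $R$ meets at most $n$ of its lines.
- Distinct $\Gamma$-translates of one line $L_i$ are disjoint.
- The orbits $\Gamma L_1,\dots,\Gamma L_n$ are distinct, so the colouring of $A$ extends $\Gamma$-invariantly to $\mathcal A$.

For the rest of this section, flats and feet refer to $\mathcal A$, and $Z=Z(\mathcal A)$.

### 4.3. Enclosing the feet in disjoint balls

**Lemma 4.6.** *There is a locally finite family of metric balls $U_0,U_1,\dots$ with disjoint closures, and there are numbers $\lambda_0\le\lambda_1\le\cdots$ tending to infinity, with the following properties.*

- **(P0)** *$U_0=B_{\lambda_0}$ contains $B_\rho$ and meets only the lines of $A$. The translates $\gamma U_0$, for $\gamma\in\Gamma$, are distinct members of the family.*
- **(P1)** *The foot of every flat lies in some $U_c$.*
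- **(P2)** *For $c\ge1$, the set $U_c\cap B_{\lambda_c}$ is nonempty, meets at most one line, and contains no foot.*
- **(P3)** *For $c\ge1$, every flat meeting $\overline{U_c}$ either meets $U_c\cap B_{\lambda_c}$ or has its foot in $U_c$.*

*Proof.* **Clusters.** For a node $p$, choose $g_p$ as in Lemma 4.4 with $x=p$. Every node in $D(p,R)$ is a node of $g_pA$, and so lies within $\rho$ of $g_p0$. Hence nodes at distance less than $R$ are at distance less than $2\rho$. Since $R>4\rho$, being at distance less than $R$ is an equivalence relation on nodes. Call its classes *clusters*.

For each cluster $c$, choose a node $p$ in it and put $g_c=g_p$ and $o_c=g_c0$. If $p$ is a node of $A$, all $n$ lines of $A$ meet $D(p,R)$, so no other line does. Thus the nodes of $A$ form a cluster, which we label $0$. Its $\Gamma$-translates are distinct by Lemma 4.4(2). For its translate by $\gamma$ we choose $g_c=\gamma$.

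Choose $\lambda_0\in(T+\rho,T+\rho+1)$ so that no foot is at distance exactly $\lambda_0$ from any $o_c$. This excludes only countably many values. Put $U_c=D(o_c,\lambda_0)$.

Distinct centres are at distance at least $R-2\rho>2\lambda_0$. So these balls form a locally finite family with disjoint closures. They contain all nodes. Every line meeting $\overline{U_c}$ belongs to $g_cA$, and (P0) holds.

**Levels.** For a cluster $c\ne0$, provisionally put $\lambda_c=d(0,o_c)-t$. Then $U_c\cap B_{\lambda_c}$ is nonempty, since $\lambda_0>t$. It meets at most one line, by (4.3) applied to $g_c^{-1}B_{\lambda_c}$.

Property (P3) is clear for the flat $B$ and for nodes. Let $L$ be a line meeting $\overline{U_c}$. Since $L\in g_cA$, there is $x\in L$ with $d(x,o_c)<\rho$. If $d(x,p_L)\le T$, then $p_L\in U_c$. Otherwise, let $y$ be the point at distance $T$ from $x$ on the geodesic from $x$ to $p_L$. Then $y\in L\cap U_c$. By (4.2) and the inequality $\cosh(a+T)\ge\cosh a\cosh T$ for $a\ge0$,
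$$e^{d(0,x)-d(0,y)}\ \ge\ \frac{\cosh d(0,x)}{\cosh d(0,y)}\ \ge\ \cosh T\ >\ e^{t+\rho}.$$
So $d(0,y)<d(0,x)-t-\rho<\lambda_c$. This proves (P3).

It may happen that $U_c\cap B_{\lambda_c}$ contains a foot. That foot must be $p_L$ for the unique line $L$ meeting this set. By (P3), every line meeting $\overline{U_c}$ then has its foot in $U_c$. In this case lower $\lambda_c$ to $d(0,p_L)$. The new set $U_c\cap B_{\lambda_c}$ is still nonempty and meets no line. So (P2) and (P3) now hold for every cluster $c\ne0$.

**Remaining feet.** Any foot not yet covered is the foot $p_L$ of a line. It is not a node, and it lies outside all the closed balls chosen so far. Add a small ball about each such foot, with level $d(0,p_L)$. Choose it so that its closure meets no other line and no other closed ball of the family. Properties (P2) and (P3) hold for these balls, and (P1) now holds.

The feet form a locally finite set, so the enlarged family can be taken locally finite. For $c\ne0$, the ball $U_c$ meets $B_{\lambda_c}$ and misses $B_{\lambda_0}$. Hence $\lambda_c>\lambda_0$, and only finitely many levels lie below any given bound. Number the balls in order of their levels. ∎

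### 4.4. The splitting

**Proposition 4.7.** *The map $\pi_1(Z_{U_0})\to\pi_1(Z)$ is injective, and $\operatorname{Sph}(Z)$ is spanned by classes of spheres mapping into the sets $Z_{U_c}$.*

*Proof.* For $m\ge0$ put
$$\Omega_m=B_{\lambda_m}\cup U_1\cup\dots\cup U_m,\qquad\Omega'_m=B_{\lambda_{m+1}}\cup U_1\cup\dots\cup U_m .$$
We first show that $Z_{\Omega_m}\to Z_{\Omega'_m}$ is a homotopy equivalence.

By (P1) and (P2), the set $\Omega'_m\setminus\Omega_m$ contains no foot. For each $y$ in this set, choose $q_y\in F_y$ with $|q_y|<|y|$ as follows.

- If $y\in\partial U_c$ for some $1\le c\le m$, use (P3) to choose $q_y\in F_y\cap U_c$, either in $B_{\lambda_c}$ or equal to the foot of $F_y$.
- Otherwise, let $q_y$ be the foot of $F_y$.

Choose a neighbourhood $O_y\subset B_{\lambda_{m+1}}$ of $y$ on which $|z|>|q_y|$. Take it so small that it meets only those lines, and only those boundaries $\partial U_1,\dots,\partial U_m$, that contain $y$. On $O_y$, the field $q_y-z$ is tangent to the lines and strictly decreases $|z|$. By convexity, it points strictly into $U_c$ along $O_y\cap\partial U_c$ for $1\le c\le m$.

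Patch these fields and the zero field on $\Omega_m$ by a partition of unity on $\Omega'_m$. The resulting field $\eta$ is tangent to the lines, vanishes outside $B_{\lambda_{m+1}}$, and never increases $|z|$. So its flow exists for all positive time.

At each point of $\Omega'_m\setminus\Omega_m$, the field $\eta$ strictly decreases $|z|$. If the point lies on $\partial U_c$ with $1\le c\le m$, then $\eta$ also points strictly into $U_c$. An orbit arriving at such a point was therefore outside $\Omega_m$ immediately beforehand. Thus $\Omega_m$ is forward invariant.

An orbit that never entered $\Omega_m$ would remain in the compact set $\{|z|\le|z(0)|\}\setminus\Omega_m$. On this set $|z|^2$ decreases at a rate bounded away from zero, which is impossible. Lemma 2.1 now gives the claimed equivalence.

Next,
$$\Omega_{m+1}=\Omega'_m\cup U_{m+1},\qquad\Omega'_m\cap U_{m+1}=B_{\lambda_{m+1}}\cap U_{m+1}.$$
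By (P2) and (2.3), the preimage of this intersection is a finite disjoint union of contractible spaces. By induction, $Z_{\Omega_m}$ is homotopy equivalent to
$$Z_{U_0}\sqcup\dots\sqcup Z_{U_m}\quad\text{with finitely many 1-cells attached,}$$
compatibly with the inclusions of the $Z_{U_c}$.

In such a space, $\pi_1(Z_{U_0})$ is a free factor of the fundamental group. The universal cover consists of universal covers of components of the $Z_{U_c}$, joined by arcs in the pattern of a tree. By the Hurewicz theorem, $\pi_2$ is therefore generated as a $\pi_1$-module by spheres in the $Z_{U_c}$.

Finally, the open sets $Z_{\Omega_m}$ increase and exhaust $Z$, so every disc or sphere in $Z$ lies in one of them. ∎

### 4.5. Proof of Theorem 4.1

The translates of $L_i$ are disjoint and locally finite. So the image $D_i$ of $L_i$ in the projective surface $\Gamma\backslash B$ is a smooth compact totally geodesic curve. By the Stover–Toledo theorem, there is a finite-index subgroup $\Gamma'\subset\Gamma$ such that every $\mathcal O(D_i)$ becomes a square on $Y=\Gamma'\backslash B$.

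For each colour $k$, the sum of the pullbacks of the $D_i$ of that colour is then the divisor of a section $s_k$ of $\mathcal L_k^{\otimes2}$, for some line bundle $\mathcal L_k$ on $Y$. Define
$$X_0=\{w_k^{\otimes2}=s_k\text{ for all }k\}\subset\mathcal L_1\oplus\dots\oplus\mathcal L_r .$$
This surface is finite over $Y$, hence projective. Line bundles on $B$ are trivial, so $X_0\times_YB\cong Z$. Thus $Z\to X_0$ is an unramified covering with group $\Gamma'$. In particular, $X_0$ is connected and has only ordinary double points.

By (P0), the translates of $U_0$ are disjoint. So $Z_{U_0}$ maps isomorphically onto an open subset $X_A\subset X_0$. Also $Z_{U_0}\cong Z(A)_{U_0}$, and the open inclusion $Z(A)_{U_0}\subset Z(A)$ is a homotopy equivalence by Lemma 2.2. This proves part 1.

Part 2 follows from Proposition 4.7, since $\pi_1(Z)$ injects into $\pi_1(X_0)$.

For part 3, every sphere in $X_0$ lifts to $Z$. By Proposition 4.7, its class is a combination of classes of spheres coming from the $Z_{U_c}$. If $U_c$ is a $\Gamma'$-translate of $U_0$, then $Z_{U_c}$ maps onto $X_A$. Otherwise, by (P0), $U_c$ is disjoint from all such translates, and $Z_{U_c}$ maps into $X_0\setminus X_A$. ∎

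## 5. Proofs of the main theorems

Given $X_0$ as in Theorem 4.1, let $X\to X_0$ be its minimal resolution. This is a smooth connected projective surface. The map collapses finitely many disjoint $2$-spheres, each of self-intersection $-2$. Up to homotopy, $X_0$ is therefore obtained from $X$ by attaching $3$-cells. So $\pi_1(X)\cong\pi_1(X_0)$, and $\pi_2(X)\to\pi_2(X_0)$ is surjective.

Let $\mathcal E\subset H_2(X,\mathbb Q)$ be the span of the exceptional spheres. Its orthogonal complement maps isometrically onto $H_2(X_0,\mathbb Q)$. This gives an orthogonal decomposition
$$\operatorname{Sph}(X)\cong\mathcal E\oplus\operatorname{Sph}(X_0).\tag{5.1}$$

### Proof of Theorem A

By Lemma 3.1 and Proposition 3.2, there is a generic finite arrangement $A$, with a node, such that $H\subset\pi_1(Z(A))$. Theorem 4.1 gives
$$H\hookrightarrow\pi_1(Z(A))\hookrightarrow\pi_1(X_0)\cong\pi_1(X).\qquad∎$$

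### Proof of Theorem B

We construct a surface whose intersection pairing is degenerate on $\operatorname{Sph}(X)$, and then apply the Hodge index theorem.

**The arrangement.** Use coordinates $(x,y)$ on $B$. Let $A$ be the two-coloured arrangement of seven lines for which $Z(A)$ is
$$u^2=xy\,(x+0.7)(y+0.7)(1.2-x-y),\qquad v^2=(0.8-x)(0.8-y).$$
All intersections of these affine lines are real points. None lies on $\partial B$, and exactly eight lie in $B$, each on two lines. So $A$ is generic. Its nodes are the vertices of two real polygons, which meet only at the origin:

- the square $K_1=[-0.7,0]^2$;
- the pentagon $K_2$ with vertices $(0,0)$, $(0.8,0)$, $(0.8,0.4)$, $(0.4,0.8)$, $(0,0.8)$.

Let $K$ be the convex hull of the nodes. By Lemma 2.2, $Z(A)\simeq Z(A)_K$. The set $K$ is the union of $K_1$, $K_2$ and two right triangles. Each triangle meets the lines only along its two legs, and deformation retracts onto them. These retractions lift, so $Z(A)\simeq Z(A)_{K_1\cup K_2}$.

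Over $K_1$ and $K_2$, both $u$ and $v$ are real. The preimage of $K_1$ consists of two disjoint spheres $S_+$ and $S_-$, distinguished by the sign of $v$. Each is the double of the square.

The preimage $\Theta$ of $K_2$ is a connected closed surface with $4$ faces, $10$ edges and $6$ vertices. It is orientable: orient each face according to the sign of $uv$. So $\Theta$ is a torus. It meets each of $S_\pm$ in one point, over the origin. Hence
$$Z(A)\simeq\Theta\vee S^2\vee S^2,\qquad\operatorname{Sph}(Z(A))=\mathbb Q[S_+]\oplus\mathbb Q[S_-].$$

**Intersection numbers.** Since the two spheres are disjoint, $S_+\cdot S_-=0$.

Next we show $S_+\cdot S_+=0$. Absorb the factors that do not vanish near $K_1$ by taking square roots. A neighbourhood of $S_+$ then becomes an open subset of
$$\{u^2=x(x+0.7)\,y(y+0.7)\}.$$
This surface is the quotient of the product of the two conics
$$\alpha^2=-x(x+0.7),\qquad\beta^2=-y(y+0.7)$$
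by $(\alpha,\beta)\mapsto(-\alpha,-\beta)$, with $u=\alpha\beta$. The preimage of $S_+$ is the product of the real circles of the two conics, and it maps to $S_+$ with degree $\pm2$. Push the first circle slightly off itself within its complex conic. The image of the displaced torus represents $\pm2[S_+]$ and is disjoint from $S_+$. Thus $S_+\cdot S_+=0$.

Finally we compute $S_+\cdot\Theta$. Near their common point, the surface is $u^2=xy$ after rescaling $u$. This is $\mathbb C^2/\{\pm1\}$, via $(x,y,u)=(a^2,b^2,ab)$. The preimages of $\Theta$ and $S_+$ in $\mathbb C^2$ are the transverse planes $\mathbb R^2$ and $(i\mathbb R)^2$. So $S_+\cdot\Theta=\pm\tfrac12$.

**The projective surface.** Apply Theorem 4.1 to $A$, and let $S\in\operatorname{Sph}(X_0)$ be the class corresponding to $S_+$. It is nonzero, because it pairs nontrivially with the class corresponding to $\Theta$.

By the computations above, $S$ is orthogonal to every sphere in $X_A$. It is represented by a cycle in $X_A$, so it is also orthogonal to every sphere in $X_0\setminus X_A$. By Theorem 4.1(3), it is orthogonal to all of $\operatorname{Sph}(X_0)$. By (5.1), the intersection pairing on $\operatorname{Sph}(X)$ is degenerate.

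**Hodge theory.** Let $V\subset H^2(X,\mathbb Q)$ be the Poincaré dual of $\operatorname{Sph}(X)$. Let $\omega$ be the pullback to $X$ of an ample class on $Y$. Then $\omega$ has type $(1,1)$ and $\omega^2>0$. Since $\pi_2(Y)=0$, we have $V\subset\omega^\perp$.

Suppose that $V$ were a sub-Hodge structure. Then there would be an orthogonal decomposition
$$V_{\mathbb R}=\big(V_{\mathbb R}\cap H^{1,1}\big)\oplus\big(V_{\mathbb R}\cap(H^{2,0}\oplus H^{0,2})\big).$$
The intersection pairing is negative definite on the first summand by the Hodge index theorem, and positive definite on the second. So it would be nondegenerate on $V$, a contradiction. Hence $\operatorname{Sph}(X)$ is not a sub-Hodge structure.

By Hopf's exact sequence, $H^2(\pi_1(X),\mathbb Q)$ is the annihilator of $\operatorname{Sph}(X)$ in $H^2(X,\mathbb Q)$. So it is not a sub-Hodge structure either. ∎
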